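\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\def\CF{{\mathcal F}}\def\CO{{\mathcal O}}\def\F{{\mathbb F}}\def\Z{{\mathbb Z}}
\def\bG{{\mathbf G}}\def\bH{{\mathbf H}}\def\m{{\mathbf m}}
\def\Aut{\mathrm{Aut}}\def\Out{\mathrm{Out}}\def\Inn{\mathrm{Inn}}
\def\Irr{\mathrm{Irr}}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\St{\mathrm{St}}\def\Tr{\mathrm{Tr}}\def\Br{\mathrm{Br}}\def\Hom{\mathrm{Hom}}

\title{Brauer's $k(B)$-conjecture for primes $p\geq 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $p\geq 7$ a $p$-block of a finite group with defect group $D$ has at most $|D|$ irreducible characters, with equality only if $D$ is abelian. For every prime, we show that a minimal counter-example has a component satisfying an explicit inequality. The proofs use the blockwise Alperin weight conjecture, established in a recent preprint, and the first result also uses the classification of finite simple groups.
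\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, $G$ a finite group and $B$ a $p$-block of $G$ with defect group $D$. The number $k(B)$ of ordinary irreducible characters in $B$ is the subject of the following conjecture.

\begin{Conjecture}\label{conj} (Brauer). With this notation:
\begin{enumerate}[\rm(i)]
\item $k(B)\leq |D|$.
\item If $k(B)=|D|$, then $D$ is abelian.
\end{enumerate}
\end{Conjecture}

Statement (i) is Problem 20 of \cite{Br}, and (ii) is the supplement considered in \cite{Ro04}.

For arbitrary blocks, Brauer and Feit \cite{BF} proved that $k(B)\leq \frac14|D|^2+1$. For $p$-solvable groups, Nagao reduced (i) to the $k(GV)$-problem. This was solved for large primes by Robinson and Thompson \cite{RT} and completed in \cite{GMRS}, and (ii) was added in \cite{Ro04}. Partial results on the non-coprime $k(GV)$-problem are in \cite{GM}, and many particular defect groups are treated in \cite{Sa}. Malle \cite{Ma} showed that for $p\geq5$ no block of a quasi-simple group is a minimal counter-example to (i). However, we know of no published reduction to quasi-simple groups, and of no published proof of (i) for any one prime.

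Conjecture~\ref{conj} is linked to the weight conjectures for fusion systems. Alperin's weight conjecture implies that $k(B)$ equals an integer $\m(\CF,\alpha)$ attached to the fusion system and the K\"ulshammer--Puig classes of $B$ (see \cite{Ro96}, \cite{KLLS}). Kessar, Semeraro, Serwene and Tuvay \cite{KSST} evaluate this integer for the Parker--Semeraro systems in two steps: they pass to the centric radical subgroups $Q$, and then sum over the orbits and stabilisers of $\Out_\CF(Q)$ on $\Irr(Q)$. We use the same expression for this integer, as a sum over centric radical subgroups, in Lemma~\ref{lem:awc}. Our main result is the following.

\begin{Theorem}\label{thm:main} Conjecture~\ref{conj} holds for all $p$-blocks of all finite groups when $p\geq 7$.
\end{Theorem}

Both of our theorems rely on the equality, for every block, of the number of irreducible Brauer characters and the number of classes of weights. This is the main theorem of the preprint \cite{OAI}. It enters only through Lemma~\ref{lem:awc}, so the theorems may also be read as consequences of Alperin's conjecture.

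The second result is valid for every prime. Let $b$ be a block of a quasi-simple group $L$, with defect group $T$. Let $\kappa(b)$ be the largest number of irreducible characters of $b$ covering one irreducible character of $O_p(L)$. Let $\Omega(b)$ be the image of the stabiliser $\Aut(L)_b$ in the outer automorphism group of the block algebra $\CO Lb$. Let $X(b)$ be the set of elements of $T$ all of whose conjugates in the fusion system of $b$ lie in $Z(T)$.

\begin{Theorem}\label{thm:red} Let $p$ be any prime and let $B$ be a counter-example to Conjecture~\ref{conj} with $|G:O_{p'}(Z(G))|$ minimal. Then $G$ has a component $L$, with a block $b$ whose defect group $T$ is non-abelian, such that $X(b)\leq Z(L)$ and
\[ |\Omega(b)|_{p'}\cdot\max\{p,\kappa(b)\}\geq |T:O_p(L)|. \]
\end{Theorem}

We do not settle Conjecture~\ref{conj} for $p=2,3,5$. Our estimates for quasi-simple groups are not strong enough at these primes.

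The main new tool, Proposition~\ref{prop:blocks}, bounds the number of \emph{blocks} of a linear group in characteristic $p$. Applied to all stabilisers at once, it lets induction take the place of a non-coprime $k(GV)$-theorem. The class function $h\mapsto|V:C_V(h)|$ that appears there is due to Kn\"orr \cite{Kn}, and related inequalities were considered by Murai \cite{Mu84}. The idea of extracting a square root of it goes back to the treatment of self-dual modules in \cite{RT}. Our square root is a product of Gauss sums of the kind studied by Kondo \cite{Ko}. Its integrality is close to results of Bonnaf\'e--Kessar \cite{BK} and Li--Shotton \cite{LS}, but we prove it directly.

Section~2 collects what we need on fusion systems and on blocks of normal subgroups. Section~3 contains the orbit-stabiliser estimate. The calculations for quasi-simple groups occupy Section~4 and are summarised in Proposition~\ref{prop:qs}. The two theorems are proved in Section~5.

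\section{Background on fusion systems and blocks}

We follow \cite{AKO} for fusion systems and Brauer pairs, and \cite{Na} for blocks. Fix a large enough complete discrete valuation ring $\CO$ of characteristic $0$ with algebraically closed residue field $\F$ of characteristic $p$. We write $\CF_B$ for the fusion system of a block $B$, $k(G)$ for the class number of $G$, and $G^\infty$ for the last term of its derived series. If $N\unlhd G$ and $\theta\in\Irr(N)$, then by \cite{Ga}
\begin{equation}\label{eq:gal} |\Irr(G|\theta)|\leq k(G_\theta/N). \end{equation}

Let $B$ have fusion system $\CF$ and K\"ulshammer--Puig classes $\alpha$. Set
\[ \m(\CF,\alpha)=\sum_{Q}\ \sum_{(\sigma,\mu)}(-1)^{|\sigma|}z(\F_\alpha I(\sigma,\mu)). \]
Here $Q$ runs over the classes of $\CF$-centric radical subgroups. The pair $(\sigma,\mu)$ runs over the $\Out_\CF(Q)$-orbits of pairs consisting of a normal chain of $p$-subgroups of $\Out_\CF(Q)$ starting at $1$ and a character $\mu\in\Irr(Q)$. The group $I(\sigma,\mu)$ is the stabiliser, and $z$ counts simple projective modules. If Alperin's conjecture holds for all $p$-blocks, then $k(B)=\m(\CF,\alpha)$; see \cite[Section~1]{KLLS} and \cite[Section~2]{KSST}.

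\begin{Lemma}\label{lem:awc} Let $R\leq D$ be normal in $\CF=\CF_B$, and let $(R,e)$ be the corresponding Brauer pair. Then $e$ is a block of $H=N_G(R,e)$ with defect group $D$, and $k(e)=k(B)$.
\end{Lemma}

\begin{proof} The block $e$ of $H$ has defect group $D$ and fusion system $N_\CF(R)=\CF$. Every centric radical subgroup $Q$ contains $R$, and $N_G(Q,e_Q)\leq H$. So $B$ and $e$ have the same K\"ulshammer--Puig class at $Q$, and hence the same $\m(\CF,\alpha)$. Now apply \cite{OAI}.
\end{proof}

We define $X(b)$ as in the introduction for a block $b$ of any finite group. Each centric subgroup contains $Z(T)$, and its $\CF_b$-automorphisms permute $X(b)$. By Alperin's fusion theorem $\langle X(b)\rangle$ is strongly closed, so $X(b)$ is a subgroup of $Z(T)$. An element $z\in T$ lies in $X(b)$ if and only if $z\in Z(Q)$ for every Brauer pair $(Q,f)$ containing $(\langle z\rangle,e_z)$.

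Let $N\unlhd G$, let $(D,\tilde e_D)$ be a maximal $B$-pair, with subpairs $(P,\tilde e_P)$, and set $T=D\cap N$. Choose a block $e_T$ of $C_N(T)$ covered by $\tilde e_T$. Denote the subpairs of $(T,e_T)$ in $N$ by $(P,e_P)$, and set $b=e_1$.

\begin{Lemma}\label{lem:cover} With this notation, the following hold.
\begin{enumerate}[\rm(i)]
\item $\tilde e_P$ covers $e_P$ for all $P\leq T$. In particular, $B$ covers $b$ and $(T,e_T)$ is a maximal $b$-pair.
\item If $b$ is $G$-stable, then $X(b)$ is normal in $\CF_B$.
\item If $G/N$ is abelian, then $X(B)\cap N\leq X(b)$, and $\Aut_{\CF_b}(P)^\infty=\Aut_{\CF_B}(P)^\infty$ for all $P\leq T$.
\end{enumerate}
\end{Lemma}

\begin{proof} Suppose that $(P,e)\leq(Q,f)$ in $N$, that $(P,\tilde e)\leq (Q,\tilde f)$ in $G$, and that $\tilde f$ covers $f$. We claim that $\tilde e$ covers $e$. We may assume that $P\unlhd Q$. The sum $\bar e$ of the $C_G(P)$-conjugates of $e$ is a $Q$-stable central idempotent of $\F C_G(P)$ with $\Br_Q(\bar e)f=f$. Hence $\Br_Q(\bar e)\tilde f\neq0$, and so $\bar e\tilde e\neq 0$. This proves the claim. Part (i) follows, since $D\cap N$ has the order of the defect groups of the blocks covered by $B$.

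If $z\in T$ is $\CF_B$-conjugate to $y$, then $y\in T$, and by (i) the pairs $(\langle z\rangle,e_z)$ and $(\langle y\rangle,e_y)$ are $G$-conjugate. So in (ii) the abelian group $X(b)$ is strongly closed in $\CF_B$, and therefore normal.

Now let $G/N$ be abelian. Multiplication by the linear $p'$-characters of $G/N$ preserves inclusion of Brauer pairs, and it is transitive on the blocks of $C_G(P)$ covering $e_P$. By the claim, if $(\langle z\rangle,e_z)\leq(Q,f)$ in $N$, then $(\langle z\rangle,\tilde e_z)\leq (Q,\tilde f)$ for some $\tilde f$. This gives $X(B)\cap N\leq X(b)$.

Finally, let $W^\sharp$ be the group of automorphisms of $P$ induced by $N_G(P,e_P)$. It contains both $\Aut_{\CF_b}(P)$ and $\Aut_{\CF_B}(P)$, and the first of these contains $[W^\sharp,W^\sharp]$. The action of $N_G(P,e_P)$ on the blocks covering $e_P$ commutes with a transitive abelian group, so it factors through an abelian group. Hence $\Aut_{\CF_B}(P)$ also contains $[W^\sharp,W^\sharp]$, which completes (iii).
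\end{proof}

For a $G$-stable block $b$ of $N$, let $G[b]$ be the normal subgroup of $G$ consisting of the elements that induce inner automorphisms of $\CO Nb$. We use two results of Dade \cite{Da}; see also \cite[Section~3]{Mu13}.
\begin{enumerate}[\rm(D1)]
\item Each block of $G[b]$ covering $b$ is covered by exactly one block of $G$.
\item $G[b]=NC$ for a subgroup $C$ of $N_G(T,e_T)$ that centralises $T$. This subgroup is determined by the groups $N_N(T,e_T)\unlhd N_G(T,e_T)$ and the block $e_T$.
\end{enumerate}

\begin{Lemma}\label{lem:inner} Suppose that $G=G[b]$ and that $B$ covers $b$. Then there is a block $B'$ of a central extension of $G/N$ by a $p'$-group, with defect group $D'$, such that $|T||D'|\leq|D|$ and each $\theta\in\Irr(b)$ is covered by at most $k(B')$ characters of $B$.
\end{Lemma}

\begin{proof} The centraliser $R$ of $N$ in $\CO Gb$ is graded by $G/N$, and each homogeneous component contains a unit. The identity component $R_1=Z(\CO Nb)$ is complete, local and central in $R$. Thus $\CO Gb=\CO Nb\otimes_{R_1}R$ and $Z(\CO Gb)=Z(R)$. The blocks of $R$ correspond bijectively to those of $\bar R=R/J(R_1)R$, which is a twisted group algebra of $G/N$ over $\F$. So $B$ determines a block $\bar RB$ of $\bar R$, and this is the block algebra of a block $B'$ of a central $p'$-extension of $G/N$.

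Set $R_\theta=R\otimes_{R_1}\CO$, using the central character of $\theta$. The number of characters of $B$ covering $\theta$ is the rank of $Z(R_\theta B)$. This is at most $\dim Z(\bar RB)=k(B')$.

Finally, take simple modules $M$ for $\F Nb$ and $M'$ for $\bar RB$, both of height zero. Then $M\otimes M'$ is a module in $B$. Hence $|G:D|_p$ divides $|N:T|_p|G:N|_p/|D'|$.
\end{proof}

\begin{Lemma}\label{lem:omega} Let $b$ be a block of a group $L$ with defect group $T$, and let $A$ be a characteristic subgroup of $T$ with $C_T(A)=A$. Let $\Inn(L)\leq\Gamma\leq\Aut(L)_b$, and let $\Omega$ be the image of $\Gamma$ in $\Out(\CO Lb)$. Set $W=\Aut_{\CF_b}(A)$, and let $\bar W\leq\Aut(A)$ be induced by the stabiliser $\Gamma_A$ of $(A,e_A)$ in $\Gamma$. Then
\[|\Omega|_{p'}\leq|\bar W:W^\infty|_{p'}.\]
Moreover, if the $p'$-elements of $\bar W/W^\infty$ have order at most $\mu$, then those of $\Omega$ have order at most $\mu^2$.
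\end{Lemma}

\begin{proof} By the Frattini argument $\Gamma=\Inn(L)\Gamma_A$. Let $\Omega_1$ be the image in $\Omega$ of $\Gamma_1=C_{\Gamma_A}(A)$. Then $\Omega/\Omega_1$ is a quotient of $\bar W/W$. So it suffices to show that $\Omega_1$ is abelian and that its $p'$-part is a section of $\Hom(W,\F^\times)$.

Set $H=N_L(A,e_A)$. The block $e_A$ of $C_L(A)$ has central defect group $A$, so $\CO C_L(A)e_A$ is a matrix algebra over $\CO A$. Each $\sigma\in\Gamma_1$ therefore induces an inner automorphism of it. After correcting by this inner automorphism, $\sigma$ multiplies each component of the $W$-graded algebra $\CO He_A$ by a unit of $\CO A$. We obtain a homomorphism $\Gamma_1\to H^1(W,(\CO A)^\times)$ whose kernel induces inner automorphisms of $\CO He_A$.

Now apply (D2) to $L\unlhd L\rtimes\Gamma$ and to $H\unlhd H\rtimes\Gamma_A$. Since $A$ is characteristic in $T$, the subgroup $C$ is the same in both cases. Hence the kernel also induces inner automorphisms of $\CO Lb$. Finally, $(\CO A)^\times=\F^\times\times(1+J(\CO A))$, and $H^1(W,1+J(\CO A))$ is annihilated by $|W|_p$.
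\end{proof}

\section{Orbits and stabilisers for modules over $\F_p$}

In this section $p$ is any prime, and $\bar\Z$ is the ring of algebraic integers. Fix a non-trivial character $\psi$ of the additive group of $\F_p$. Let $I$ be the proper ideal of $\bar\Z$ generated by $1-\psi(1)$.

\begin{Proposition}\label{prop:gauss} Let $V=\F_p^n$. There is a $\bar\Z$-linear combination $\Theta$ of the irreducible characters of $\GL(V)$, with cyclotomic values, such that:
\begin{enumerate}[\rm(i)]
\item $|\Theta(g)|^2=|V:C_V(g_{p'})|$ for all $g\in\GL(V)$;
\item $\Theta(1)=1$, and $\Theta(h)\in I$ for all $p$-regular $h\neq 1$.
\end{enumerate}
\end{Proposition}

\begin{proof} Choose generators $\zeta_m$ of $\F_{p^m}^\times$, for $m\geq1$, compatible with the norm maps. Write $\Tr_m$ for the trace from $\F_{p^m}$ to $\F_p$, and $t\mapsto\hat t$ for the lifting of roots of unity that defines Brauer characters. For $t\in\F_{p^m}^\times$ consider the Gauss sum
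\[ g_m(t)=-\sum_{j=0}^{p^m-2}\hat t^{\,j}\,\psi(\Tr_m\zeta_m^j). \]
We have $g_m(1)=1$ and $g_m(t^p)=g_m(t)$. If $t\neq1$, then $|g_m(t)|^2=p^m$ and $g_m(t)\in I$. By the Hasse--Davenport relation, $g_{mr}(t)=g_m(t)^r$.

For $p$-regular $h\in\GL(V)$, let $\theta(h)$ be the product of the numbers $g_m(t)$ over the irreducible factors of the characteristic polynomial of $h$, counted with multiplicity. Here $m$ is the degree of the factor and $t$ is one of its roots. Set $\Theta(g)=\theta(g_{p'})$. Then (i) and (ii) hold, and it remains to prove integrality.

Write $\langle\ ,\ \rangle'$ for the inner product on $\GL(V)$ with the sum restricted to $p$-regular elements. For $w\in S_n$ let $T_w=\prod_c\F_{p^{|c|}}^\times$ be the corresponding maximal torus, where $c$ runs over the cycles of $w$. On $T_w$ we have $\theta((t_c))=\prod_cg_{|c|}(t_c)$. The Steinberg character is $\St=\frac1{n!}\sum_w\mathrm{sgn}(w)R_{T_w}(1)$. So, by the character formula for $R_{T_w}(1)$ (see \cite[Chapter~7]{Ca}), any class function $f$ on the $p$-regular elements satisfies
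\[ \langle f,\St\rangle'=\frac1{n!}\sum_{w\in S_n}\mathrm{sgn}(w)\langle f,1\rangle_{T_w}. \]

For $\lambda\in\Z^n$ let $m_\lambda$ be the monomial symmetric function in the lifted eigenvalues. Every simple $\bar\F_p\GL(V)$-module is the restriction of a rational module, so every Brauer character is a $\Z$-linear combination of the $m_\lambda$. For a word $u=(u_0,\dots,u_{m-1})$ of integers, set
\[ F(u)=\psi\bigl(\Tr_m\zeta_m^{u_0+u_1p+\dots+u_{m-1}p^{m-1}}\bigr). \]
This is invariant under rotation of $u$. Since the $\zeta_m$ are compatible, the $r$-fold repetition $u^r$ satisfies $F(u^r)=F(u)^r$. The mean of $g_m(t)\hat t^{-j}$ over $t\in\F_{p^m}^\times$ is $-\psi(\Tr_m\zeta_m^j)$. Therefore
\[ (-1)^n\langle\theta,\St\cdot m_\lambda\rangle'=\frac1{n!}\sum_{w\in S_n}\ \sum_{\mu\in S_n\lambda}\ \prod_cF(\mu|_c), \]
where $\mu|_c$ is the word obtained by reading $\mu$ along the cycle $c$.

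Take commuting variables $y_i$, for $i\in\Z$, and write $y^u=\prod_ry_{u_r}$. By the exponential formula, the right hand side is the coefficient of $y^\lambda$ in
\[ \exp\Bigl(\sum_{m\geq1}\frac1m\sum_{u\in\Z^m}F(u)y^u\Bigr)=\prod_u\bigl(1-F(u)y^u\bigr)^{-1}. \]
The product runs over the rotation classes of words that are not proper powers. Hence $\langle\theta,\St\cdot\varphi\rangle'\in\bar\Z$ for every virtual Brauer character $\varphi$.

On $p$-regular elements the values of $\St$ are of the form $\pm p^j$, so $\St^{-1}$ is a polynomial in $\St$ over $\Z[1/p]$. Thus $\langle\theta,\varphi\rangle'\in\bar\Z[1/p]$ for all $\varphi$. If $E$ is a $p'$-subgroup of $\GL(V)$ and $\chi\in\Irr(E)$, then Frobenius reciprocity gives
\[\langle\theta,\chi\rangle_E\in\bar\Z[1/p]\cap\bar\Z[1/|E|]=\bar\Z.\]
An elementary subgroup of $\GL(V)$ is the direct product of a $p$-group and such a group $E$, and the restriction of $\Theta$ to it is inflated from $E$. The result follows from Brauer's characterisation of characters with coefficients in $\bar\Z$ \cite[Theorem~8.4]{Is}.
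\end{proof}

Call an $\F_pK$-module \emph{$p'$-faithful} if the kernel of the action is a $p$-group.

\begin{Proposition}\label{prop:blocks} Let $V$ be a $p'$-faithful $\F_pK$-module. Then the number of $p$-blocks of $K$ is at most
\[ \frac1{|K|}\sum_{g\in K}|V:C_V(g_{p'})|. \]
\end{Proposition}

\begin{proof} Pull $\Theta$ back to $K$ and write $\Theta=\sum_\chi a_\chi\chi$. The $a_\chi$ are cyclotomic integers, and the displayed rational number is $\sum_\chi|a_\chi|^2$. If $a_\chi\neq0$, then the mean of the Galois conjugates of $|a_\chi|^2$ is at least $1$, by the inequality of arithmetic and geometric means. So it suffices to show that each block contains a character with non-zero coefficient.

Let $\chi\in\Irr(K)$ have central character $\omega_\chi$. Summing over the $p$-regular classes $C$ of $K$, we have
\[ \sum_{h\ p\text{-regular}}\Theta(h)\overline{\chi(h)}=\chi(1)\sum_C\Theta(C)\overline{\omega_\chi(C)}. \]
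The last sum is congruent to $1$ modulo $I$, so it is non-zero. By block orthogonality, only the constituents of $\Theta$ in the block of $\chi$ contribute to the left hand side.
\end{proof}

\begin{Proposition}\label{prop:orbits} Let $M\unlhd G$, let $Q=G/M$, and let $\mathcal X$ be a $Q$-stable subset of $\Irr(M)$. Let $V$ be a $p'$-faithful $\F_pQ$-module. Suppose that Conjecture~\ref{conj}(i) holds for all blocks of all subgroups of $Q$. Then the number of irreducible characters of $G$ covering a member of $\mathcal X$ is at most
\[ \frac{|Q|_p}{|Q|}\sum_{g\in Q}|\mathcal X^g|\,|V:C_V(g_{p'})|. \]
\end{Proposition}

\begin{proof} By \eqref{eq:gal}, the number in question is at most $\sum_{\chi\in\mathcal X/Q}k(Q_\chi)$. Each block of $Q_\chi$ has at most $|Q|_p$ characters. By Proposition~\ref{prop:blocks}, the sum is at most
\[ |Q|_p\sum_{\chi\in\mathcal X}\frac{|Q_\chi|}{|Q|}\cdot\frac1{|Q_\chi|}\sum_{g\in Q_\chi}|V:C_V(g_{p'})|. \]
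Interchanging the two sums gives the result.
\end{proof}

\section{Calculations for quasi-simple groups}

Throughout this section $p\geq7$, the group $L$ is quasi-simple, and $b$ is a block of $L$ with non-abelian defect group $T$ such that $X(b)\leq Z(L)$. Set $\omega=|\Omega(b)|_{p'}$ and $\kappa=\kappa(b)$. We will prove the following.

\begin{Proposition}\label{prop:qs} We have $\omega\cdot\max\{p,\kappa\}<|T:O_p(L)|$.
\end{Proposition}

In each case below, the upper bound that we use for $\kappa$ is at least $p$, so we do not mention the maximum again.

Let $P(x)=\prod_{i\geq1}(1-x^i)^{-1}$. For a power $s>1$ of $p$, define $c(s,w)$ by
\[ \prod_{j\geq0}P(x^{p^j})^s=\sum_{w\geq0}c(s,w)x^w. \]

\begin{Lemma}\label{lem:c} We have $c(s,w)\leq s^w$ for all $w$, and $c(s,w)\leq2^{1-w}s^w$ for $w\geq7$.
\end{Lemma}

\begin{proof} Set $v_w=(2/s)^wc(s,w)$. Logarithmic differentiation gives
\[wv_w=\sum_{n=1}^w\gamma_nv_{w-n},\qquad \gamma_n=2^ns^{1-n}\tau(n),\qquad \tau(n)=\sum_{p^j\mid n}p^j\sigma(n/p^j),\]
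where $\sigma$ is the sum of divisors function. The first six values of $\tau$ are $1,3,4,7,6,12$. Also $\tau(7)\leq15$, and $\tau(n)\leq n^2$ for $n\geq8$. Hence $\sum_n\gamma_n<4.87$, and each of $\gamma_1,\dots,\gamma_7$ is largest when $p=s=7$. In that case $c(s,0),\dots,c(s,7)$ are
\[ 1,\ 7,\ 35,\ 140,\ 490,\ 1547,\ 4522,\ 12412. \]
So in general $v_w<3.27$ for $w\leq7$, and $v_7<2$. By induction, $v_w\leq4.87\cdot3.27/8<2$ for $w\geq8$. Since $v_0=1$ and $v_1=2$, both assertions follow.
\end{proof}

\subsection{Alternating groups, sporadic groups and the defining characteristic}

\begin{Proposition}\label{prop:easy} Proposition~\ref{prop:qs} holds if $S=L/Z(L)$ is alternating, sporadic, or of Lie type in characteristic $p$.
\end{Proposition}

\begin{proof} In these cases $O_p(L)=1$, and $\kappa\leq k(S)$ by \eqref{eq:gal}.

If $S$ is sporadic, then $p\leq 13$ and $k(S)|\Out(S)|\leq216<p^3\leq|T|$ by \cite{Atlas}.

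If $S$ is alternating, then $b$ is covered by a block of weight $w$ of a symmetric group or of a double cover of one. The group $T$ is isomorphic to a Sylow $p$-subgroup of $S_{pw}$, so $w\geq p$. The labelling by $p$-quotients or $\bar p$-quotients \cite{Ol93} shows that the covering block has at most $2c(p,w)$ characters. Hence $\omega\kappa\leq8c(p,w)<p^w<|T|$.

Let $S$ be of Lie type over $\F_q$, where $q=p^f$, with rank $r$ and $N$ positive roots. Then $T$ is a Sylow subgroup of order $q^N$, and $r\geq2$. In types $A_2$ and ${}^2A_2$, let $d\in\{1,3\}$ be the order of the Schur multiplier. Then $k(S)\leq(q^2+q+12)/d$ by \cite{SF}, and $|\Out(S)|=2df$. So $\omega\kappa\leq2f(q^2+q+12)<q^3$.

In the other types, $\kappa\leq q^r+68q^{r-1}<11q^r$ by \cite[Theorem~1.1]{FG}. Set $x=f(N-r)$. In type $B_2$ we have $|\Out(S)|=x\geq2$. Otherwise $|\Out(S)|\leq3x$ and $x\geq3$. In both cases $11|\Out(S)|<7^x\leq q^{N-r}$.
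\end{proof}

\subsection{Set-up in non-defining characteristic}

For the rest of the section, $L/Z(L)$ is of Lie type over $\F_q$ with $p\nmid q$. Since the Sylow $p$-subgroups are non-abelian, the Schur multiplier is not exceptional. By \cite[Theorem~4.10.2]{GLS}, either $L$ is classical of rank at least $6$, or $p=7$, $q\equiv\pm1\pmod7$ and $L$ has type $E_7$ or $E_8$.

Lift $b$ to the universal cover of $L$. This preserves $|T:O_p(L)|$ and the hypothesis on $X(b)$, and it does not decrease $\omega$ or $\kappa$. So we may assume that $L=\bG^F$ with $\bG$ simple and simply connected.

Let $\bG\leq\tilde\bG$ be a regular embedding and set $\tilde L=\tilde\bG^F$. If $L=\SL_n^\epsilon(q)$ we take $\tilde L=\GL_n^\epsilon(q)$, where $\epsilon=-1$ indicates the unitary group. Let $\tilde b$ be a block of $\tilde L$ covering $b$, with defect group $\tilde T$. After conjugating we may assume that $b$ and $\tilde b$ are related as in Lemma~\ref{lem:cover}.

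Let $\omega_d$ be the $p'$-part of the order of the image of $\tilde L_b$ in $\Omega(b)$. For $\chi\in\Irr(\tilde b)$, the constituents of $\chi|_L$ in $b$ form a single $\tilde L_b$-orbit. So their number has $p'$-part at most $\omega_d$.

We use the following known results.
\begin{enumerate}[\rm(U1)]
\item By \cite[Theorem~1.4]{En}, there is a connected reductive group $\bH$, dual to the centraliser of a semisimple $p'$-element of $\tilde\bG^*$, with the following property. Some unipotent block of $\bH^F$ has the same number of irreducible characters as $\tilde b$ and an isomorphic fusion system.
\item These two invariants of a unipotent block are unchanged by central isogenies of degree prime to $p$ (see \cite{CE}). In type $A$, the group $\bH^F$ is a direct product of groups $\GL_m^\pm(q^d)$. In the other classical types, up to isogenies of $2$-power degree, $\bH$ is the product of $Z(\tilde\bG)$, some general linear groups, and at most two symplectic or special orthogonal groups.
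\item A unipotent block of positive defect of a finite general linear, unitary, symplectic or special orthogonal group has a weight $w\geq1$. Its defect group is $C_s\wr U_w$, where $s>1$ is a power of $p$ and $U_w$ is a Sylow $p$-subgroup of $S_w$. The automiser of the base group $C_s^w$ is the monomial reflection group $G(e,1,w)$ or $G(e,2,w)$, where $e\mid p-1$. The case $e=1$ occurs only for $\GL_w^\pm(q^d)$ with centre of order divisible by $p$. The number of irreducible characters is at most the coefficient of $x^w$ in
\[ P(x)^{e+(s-1)/e}\prod_{j\geq1}P(x^{p^j})^{(s-s/p)/e}, \]
or at most twice this for even-dimensional orthogonal groups. See \cite{FS}, \cite{Ol84}, \cite{CE} and \cite[Section~5]{Ma}.
\end{enumerate}
The coefficient in (U3) is at most $c(s,w)$, since $e+(s-1)/e\leq s$. By Lemma~\ref{lem:c},
\begin{equation}\label{eq:slack}
\frac{c(s,w)}{|C_s\wr U_w|}\leq\frac1{2^{p-1}p}\qquad\text{if } w\geq p.
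\end{equation}

In each case below, $T$ has an abelian normal subgroup $A$ with $[A,x,x]\neq1$ for all $x\in T\setminus A$. Then $C_T(A)=A$, and $A$ contains every abelian normal subgroup of $T$. So Lemma~\ref{lem:omega} applies, and we keep its notation. By Lemma~\ref{lem:cover}(iii), the group $W^\infty$ can be computed in $\CF_{\tilde b}$. The kernel of the action of $\bar W$ on the group $V=\{a\in A:a^p=1\}$ is a $p$-group.

Suppose that we are not in the case $L=\SL_n^\epsilon(q)$ with $p\mid q-\epsilon$. Then $O_p(L)=1$, and $\tilde L=\tilde Z\times L'$ with $\tilde Z=O_p(Z(\tilde L))$ and $p\nmid|L':L|$. Let $b'$ be the block of $L'$ covered by $\tilde b$. It has defect group $T$, and Lemma~\ref{lem:cover}(iii) gives $X(b')=1$. Thus
\begin{equation}\label{eq:prime}
X(\tilde b)=\tilde Z,\qquad \CF_{b'}\cong\CF_{\tilde b}/X(\tilde b),\qquad \kappa\leq\omega_d\,k(b')=\omega_d\,k(\tilde b)/|\tilde Z|.
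\end{equation}

\subsection{Results for classical groups}

\begin{Proposition}\label{prop:classical} Proposition~\ref{prop:qs} holds if $L$ is classical, provided that $p\nmid q-\epsilon$ when $L=\SL_n^\epsilon(q)$.
\end{Proposition}

\begin{proof} By (U1) and (U2), $\CF_{\tilde b}$ is the direct product of the trivial fusion system on a copy of $\tilde Z$ and $r\geq1$ systems as in (U3), with parameters $(s_i,e_i,w_i)$. A factor with $w_i<p$ or $e_i=1$ would enlarge $X(\tilde b)$. So by \eqref{eq:prime}, $w_i\geq p$ and $e_i\geq2$ for all $i$, and $\CF_{b'}$ is the product of these $r$ systems. Let $\delta=1$ in type $A$ and $\delta=4$ otherwise. By \eqref{eq:slack} it suffices to prove that
\begin{equation}\label{eq:goal} \delta\,\omega\,\omega_d<(2^{p-1}p)^r. \end{equation}
Outside type $A$ we have $\omega_d\leq4$.

Let $A$ be the product of the base groups. Then $V=\bigoplus_iV_i$ and $W^\infty=\prod_iW_i$. Here $W_i\leq\GL(V_i)$ consists of the monomial matrices with even underlying permutation whose non-zero entries are $e_i$-th roots of unity with product $1$. The $V_i$ are irreducible and pairwise non-isomorphic, so $\bar W$ permutes them.

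The normaliser of $W_i$ in $\GL(V_i)$ normalises the diagonal subgroup of $W_i$, which is its solvable radical. It is therefore monomial. A diagonal matrix normalises $W_i$ only if the ratios of its entries are $e_i$-th roots of unity. So the normaliser is $\F_p^\times G(e_i,1,w_i)$, and its quotient by $W_i$ is abelian of order $2(p-1)$ and exponent $p-1$.

By Lemma~\ref{lem:omega}, $\omega_d\leq\omega\leq m$, where $m=(2p-2)^rr!$. So the left hand side of \eqref{eq:goal} is at most $\max\{m^2,16m\}$. This proves \eqref{eq:goal} for $r\leq2$. The closest cases have $p=7$, where the inequalities are $192<448$ and $288^2<448^2$.

Let $r\geq3$. An element of $S_r$ has order at most $3^{r/3}$, so we may take $\mu=(p-1)3^{r/3}$ in Lemma~\ref{lem:omega}. The group $\Out(L)$ has a normal series whose factors are the group of diagonal automorphisms, a cyclic group, and a group of order at most $2$. The first factor is cyclic in type $A$ and has order at most $4$ otherwise. Hence $\omega_d\leq\mu^2$ and $\omega\leq2\mu^4$ in type $A$, and $\omega\leq8\mu^2$ otherwise. In all types,
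\[\delta\omega\omega_d\leq2\mu^6=2(p-1)^69^r.\]
Since $2(p-1)^6<(2^{p-1}p/9)^3$ for $p\geq7$, we obtain \eqref{eq:goal}.
\end{proof}

\begin{Proposition}\label{prop:linear} Proposition~\ref{prop:qs} holds if $L=\SL_n^\epsilon(q)$ and $p\mid q-\epsilon$.
\end{Proposition}

\begin{proof} We use the explicit description of $\tilde b$ in \cite{FS} and \cite{Bro}. Set $s_0=(q-\epsilon)_p$. We have $\bH^F=\prod_{i=1}^r\GL_{w_i}^\pm(q^{d_i})\leq\tilde L$, and $\tilde b$ corresponds to its principal block. Moreover $\tilde T=\prod_iC_{s_i}\wr U_{w_i}$ with $s_i\geq s_0$, and all $e_i$ equal $1$.

The characters of $\tilde b$ are labelled by the classes of pairs consisting of a $p$-element $t\in\bH^F$ and a unipotent character of its centraliser. The group $Y=\Irr(\tilde L/L)_p$, of order $s_0$, acts by multiplying $t$ by scalars. The central character on $Z(\tilde L)_p$ is given by $\det t$.

The group $Z(\bH^F)_p=\prod_iC_{s_i}$ lies in $X(\tilde b)$. By Lemma~\ref{lem:cover}(iii), the kernel of $\det$ on this group lies in $Z(L)$, so it has order at most $s_0$. The image has order at most $s_0$, and at most $s_0/p$ if $p$ divides every $w_i$. Hence $r\leq2$, and if $r=2$ then some $w_i$ is prime to $p$. If $w_i<p$, then the abelian factor $C_{s_i}^{w_i}$ lies in $X(\tilde b)$ and contains no non-trivial scalar. It therefore meets $L$ trivially, and so $w_i=1$. Let $r'\in\{1,2\}$ be the number of $i$ with $w_i\geq p$.

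We first bound $\omega$. Let $A$ be the intersection of $L$ with the product of the base groups, which has $u=\sum_i w_i$ cyclic coordinates. The determinant is surjective from each coordinate onto $C_{s_0}$, so $A$ projects onto any two coordinates. The weights of $A$ on the natural module over $\bar\F_q$ thus form $u$ orbits under $\lambda\mapsto\lambda^{\epsilon q}$, one for each coordinate.

Since $\epsilon q\equiv1\pmod p$, the group of automorphisms of $A$ that permute these weights maps to $S_u$ with kernel a $p$-group. The image of $W^\infty$ is $\prod_{w_i\geq p}A_{w_i}$. Its index $m$ in its normaliser in $S_u$ is $2$ if $r'=1$, and at most $8$ if $r'=2$. Elements of $\tilde L$ normalising $A$ permute the weights. Any automorphism of $L$ normalising $A$ does so up to a power map on $A$. By Lemma~\ref{lem:omega},
\[ \omega_d\leq m,\qquad\omega\leq(p-1)m. \]

We next bound $\kappa$. Set $Z_p=O_p(L)$ and let $\nu\in\Irr(Z_p)$. A character $\chi\in\Irr(\tilde b)$ covers at most $\omega_d|Y_\chi|$ characters of $b$, and its $Y$-orbit has length $s_0/|Y_\chi|$. Since $|\tilde T|\leq s_0|T|$, we get
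\begin{equation}\label{eq:SL}
\frac{|\Irr(b|\nu)|}{|T:Z_p|}\leq\frac{\omega_d|Z_p|}{|\tilde T|}\sum_{\chi\in\Irr(\tilde b|\nu)}|Y_\chi|^2.
\end{equation}
If a scalar $z$ fixes $\chi$, then comparing determinants in the $i$-th factor gives $z^{w_i}=1$. So $|Y_\chi|\leq(w_i)_p$. Multiplication of $t$ by the central $p$-elements of the $i$-th factor permutes $\Irr(\tilde b)$, and it multiplies $\det t$ by arbitrary $w_i$-th powers in $C_{s_0}$. Hence $|Z_p|\,|\Irr(\tilde b|\nu)|\leq(w_i)_p\,k(\tilde b)$.

If some $w_i$ is prime to $p$, then by Lemma~\ref{lem:c} and \eqref{eq:slack} the right hand side of \eqref{eq:SL} is at most $\omega_d(2^{p-1}p)^{-r'}$. This suffices, because $(p-1)m^2<(2^{p-1}p)^{r'}$.

Otherwise $r=1$. Write $s=s_1$ and $w=w_1$, so that $p\mid w$. A character of $\tilde b$ is given by one partition for each elementary divisor whose roots are $p$-elements. There are $s$ such divisors of degree $1$, and $s-s/p$ of each degree $p^j$ with $j\geq1$. The subgroup of order $p$ of $Y$ acts freely on those of degree $1$. So the number of $\chi$ with $Y_\chi\neq1$ is at most $c(s,w/p)\leq s^{w/p}$.

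We have $|Z_p|\leq s$ and $|\tilde T|\geq w_ps^w$. Hence the right hand side of \eqref{eq:SL} is at most
\[ \omega_d\bigl(2^{1-w}+w^2s^{1+w/p-w}/p\bigr)\leq\omega_d\bigl(2^{1-w}+w^27^{-6w/7}\bigr)\leq\omega_d\,2^{2-p}. \]
Since $\omega\omega_d\leq4(p-1)<2^{p-2}$, the result follows.
\end{proof}

\subsection{Results for $E_7$ and $E_8$}

\begin{Proposition}\label{prop:exc} Proposition~\ref{prop:qs} holds if $p=7$, $q\equiv\pm1\pmod 7$ and $L$ has type $E_7$ or $E_8$.
\end{Proposition}

\begin{proof} The group $\bH$ has a unique simple component $\bH_1$ whose Weyl group has order divisible by $7$. The Sylow $7$-subgroups of $\bH_1^F$ are non-abelian.

Suppose that $\bH_1$ has type $A_6$. It is simply connected, since $7$ is a good prime for $\bG$, and $Z(\bH_1^F)$ has order $7$. This centre and $\tilde Z$ generate a central subgroup of $\bH^F$ larger than $\tilde Z$, contrary to \eqref{eq:prime}. So $\bH_1$ has type $A_7$, $A_8$, $D_7$, $D_8$, $E_7$ or $E_8$.

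Up to an isogeny of degree prime to $7$, $\bH$ is now a product $\bH_1\times\bH_2$, where $\bH_2^F$ has abelian Sylow $7$-subgroups. By \eqref{eq:prime}, $b'$ has the same fusion system and the same number of characters as a unipotent block of $\bH_1^F$ with non-abelian defect groups.

So $T$ has a homocyclic subgroup $A$ of index $7$. Its automiser in $\CF_{b'}$ is a Weyl group of type $A_7$, $A_8$, $B_7$, $D_7$, $D_8$, $E_7$ or $E_8$, acting by reflections. In each case $W^\infty$ is absolutely irreducible on $V$ and has index at most $12$ in its normaliser in $\GL(V)$. In types $B$ and $D$ this was shown in the proof of Proposition~\ref{prop:classical}. In the other types it holds because $|\Out(W^\infty)|\leq2$. Thus $\omega\leq12$. Since $\omega_d\leq2$, it suffices to show that $k(b')<|T|/24$.

Suppose that $\bH_1$ is classical. Then (U3) and \eqref{eq:slack} give $k(b')\leq|T|/224$. In types $A_7$ and $A_8$ we use here that $7\nmid 8\cdot 9$, so that passing to the general linear or unitary group multiplies $k(b')$ and $|T|$ by the same factor.

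Let $\bH_1$ have type $E_7$ or $E_8$. The characters of a unipotent block lie in the Lusztig series of $7$-elements $t$ of the dual group. Each centraliser $C(t)$ is connected and simply laced, of semisimple rank at most $8$. So it has at most $2^8$ unipotent characters (see \cite[Chapter~13]{Ca}).

It remains to count the classes of $t$. A Sylow $7$-subgroup of the dual group has the same structure as $T$, and we use the same notation for it. Let $s$ be the exponent of $A$. The Weyl group contains a reflection subgroup $S_8$, whose reflection module $(\Z/s)^7$ is a direct summand of $A$. The number of $S_8$-orbits on this summand is $\frac1s\binom{s+7}{8}\leq429(s/7)^7$. So at most $|A|/1919$ classes meet $A$. Each of the $6|A|$ elements of $T\setminus A$ has at least $7^6$ conjugates under $A$. Hence
\[ k(b')\leq2^8\Bigl(\frac1{1919}+\frac6{7^6}\Bigr)\frac{|T|}7<\frac{|T|}{47}.\qedhere \]
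\end{proof}

Propositions~\ref{prop:easy}--\ref{prop:exc} and the classification of finite simple groups prove Proposition~\ref{prop:qs}.

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:red}}

\begin{proof}[Proof of Theorem~\ref{thm:red}] Set $Z=O_{p'}(Z(G))$. By the Fong--Reynolds correspondence and minimality, every block of a normal subgroup that is covered by $B$ is $G$-stable.

Suppose that $Z\leq N\unlhd G$ and that $B$ covers a nilpotent block of $N$. By \cite{KP}, $B$ is Morita equivalent to a block, with isomorphic defect group, of a central $p'$-extension of a group of order $|G:N||D\cap N|$. By minimality, $N/Z$ is a $p$-group. In particular, $O_{p'}(G)=Z$.

Assume first that $G$ has no components, so that $F^*(G)=O_p(G)\times Z$. Then $D$ is a Sylow $p$-subgroup, and $k(B)\leq k(\bar G)$ by \eqref{eq:gal}, where $\bar G=G/Z$. Set $M=O_p(\bar G)$ and $Q=\bar G/M$. We have $C_{\bar G}(M)\leq M$ and $M\neq1$. So $V=M/\Phi(M)$ is $p'$-faithful for $Q$, and by minimality Proposition~\ref{prop:orbits} applies with $\mathcal X=\Irr(M)$.

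Let $g\in Q$, and lift $g_{p'}$ to a $p'$-element $h$ of $\bar G$. Every $h$-stable class of $M$ meets $C_M(h)$, and $C_V(h)$ is the image of $C_M(h)$. Therefore
\[ |\Irr(M)^g|\,|V:C_V(h)|\leq|C_M(h)|\,|M:C_M(h)|=|M|. \]
This gives $k(B)\leq|Q|_p|M|=|D|$. If equality holds, then it holds in the displayed inequality for every $g$. Taking $g=1$ shows that $M$ is abelian. Taking $g$ to be a $p$-element shows that $g$ centralises $M$, so that $g=1$. Hence $D\cong M$ is abelian, and $B$ is not a counter-example.

So $G$ has a component $L$. Let $L=L_1,\dots,L_n$ be its conjugates, and set $N=L_1\cdots L_nZ$. Let $c$ be the block of $N$ covered by $B$, with defect group $T_N$. It covers $G$-conjugate blocks $b=b_1,\dots,b_n$ of the $L_i$, with defect groups $T=T_1,\dots,T_n$. The system $\CF_c$ is the central product of the $\CF_{b_i}$, and
\[|T_N|=|O_p(N)|\,|T:O_p(L)|^n.\]

By Lemma~\ref{lem:cover}(ii), $X(c)$ is normal in $\CF_B$. By Lemma~\ref{lem:awc} and minimality, $X(c)$ is normal in $G$. Hence $X(b)\leq X(c)\cap L\leq Z(L)$. If $T$ were abelian, then $T=X(b)$ would be central and $c$ would be nilpotent, which was excluded above. So $T$ is non-abelian.

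Let $K=G[c]$, and let $K_1$ be the kernel of the action of $G$ on $\{L_1,\dots,L_n\}$. No $T_i$ is central in $L_i$, so (D2) gives $K\leq K_1$. An element of $K_1$ that is inner on each $\CO L_ib_i$ lies in $K$. Hence $|K_1:K|_{p'}\leq\omega^n$, where $\omega=|\Omega(b)|_{p'}$.

Let $B_K$ and $B_1$ be the blocks of $K$ and $K_1$ covered by $B$. By (D1), $B$ is the only block covering $B_K$, so $|D|=|D\cap K||G:K|_p$ (see \cite[Theorem~9.17]{Na}). Apply Lemma~\ref{lem:inner} to $B_K$. By minimality $k(B')\leq|D'|$. So each $\theta\in\Irr(c)$ is covered by at most $|D\cap K:T_N|$ characters of $B_K$, and hence by at most $|K_1:K||D\cap K:T_N|$ characters of $B_1$.

Set $Q=G/K_1\leq S_n$, and let $g\in Q$ have $\ell$ cycles. Let $y\in G$ be any preimage of $g$. A $y$-stable character in $\Irr(c)$ is determined by its central character on $O_p(N)$ together with its constituent on one $L_i$ from each cycle. So $|\Irr(c)^y|\leq|O_p(N)|\kappa(b)^\ell$. The number of $g$-stable $K_1$-orbits on $\Irr(c)$ is the mean of $|\Irr(c)^y|$ over these $y$. Consequently,
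\[ |\Irr(B_1)^g|\leq|K_1:K|\,|D\cap K:T_N|\,|O_p(N)|\,\kappa(b)^\ell. \]

The permutation module $V=\F_p^n$ is faithful for $Q$, and $|V:C_V(g_{p'})|\leq p^{n-\ell}$. Proposition~\ref{prop:orbits} with $\mathcal X=\Irr(B_1)$ now gives
\begin{align*}
k(B)&\leq|G:K|_p\,\omega^n\,|D\cap K:T_N|\,|O_p(N)|\max\{p,\kappa(b)\}^n\\
&=|D|\left(\frac{\omega\max\{p,\kappa(b)\}}{|T:O_p(L)|}\right)^n.
\end{align*}
Since $B$ is a counter-example, $k(B)\geq|D|$. This gives the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}] For $p\geq7$, the component supplied by Theorem~\ref{thm:red} in a minimal counter-example would contradict Proposition~\ref{prop:qs}.
\end{proof}

\end{document}
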